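\documentclass[letterpaper]{article}
\usepackage[margin=1.4in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\codim}{codim}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\title{A Tsen--Lang theorem for power series in several variables}
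\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A question going back to Lang asks whether $k((x_1,\ldots,x_n))$ is a $C_n$ field when $k$ is
algebraically closed. We prove two theorems in this direction, valid for every $n$. Over a
complete regular local ring of dimension $n$ with algebraically closed residue field, in equal
or mixed characteristic, a form of degree $d\geq 2$ has a non-trivial zero if its Birch rank
away from the closed point is at least $(2n+1)\,n!\,(d-1)^n+n$. The exponent $n$ is optimal.
In equal characteristic zero, the exact bound $d^n$ holds outside a set of forms of infinite
codimension. We do not settle the question for arbitrary forms.

\paragraph{Key Words}
$C_i$ fields, power series rings, Birch rank, multiplicities, jets.

\paragraph{Mathematics Subject Classification 2020}
Primary: 11E76, 13J10. Secondary: 11D88, 13H15, 14E18.
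\end{abstract}

\section{Introduction}

Let $K$ be a field. A form over $K$ is isotropic if it has a zero other than the origin, and
$K$ is a $C_i$ field if every form of degree $d$ in more than $d^i$ variables is isotropic.
By the theorem of Tsen and Lang~\cite{lang}, the function field of an $n$-dimensional variety
over an algebraically closed field is $C_n$. The local analogue concerns the fraction field
$k((x_1,\ldots,x_n))$ of the ring $k[[x_1,\ldots,x_n]]$.

\begin{question}[Lang]\label{q:lang}
If $k$ is algebraically closed, is $k((x_1,\ldots,x_n))$ a $C_n$ field?
\end{question}

A dimension count shows both why one expects this and where the difficulty lies. Let $f$ be a
form of degree $d$ in $N$ variables over $R=k[[x_1,\ldots,x_n]]$, and let $\m$ be the maximal
ideal. The congruence $f(v)\equiv 0\bmod\m^M$ imposes about $M^n/n!$ conditions on the Taylor
coefficients of $v\in R^N$. Its obvious solutions, those vanishing to order $M/d$, have
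codimension about $N(M/d)^n/n!$. So there are other solutions when $N>d^n$. If $n=1$, one
divides them by a power of $x_1$ and passes to a limit. If $n\geq 2$, there is nothing to
divide by, and the solutions may tend to zero as $M$ grows.

The case $n=1$ is due to Lang~\cite{lang}, who treated all complete discretely valued fields
with algebraically closed residue field. Greenberg~\cite{greenberg-points} showed that $k((x))$
is $C_{i+1}$ when $k$ is $C_i$. This handles the iterated fields $k((x_1))\cdots((x_n))$, which
are much larger than the fields considered here.

In several variables, the results known to us concern forms of a special shape. For $n=2$,
Choi, Dai, Lam, and Reznick~\cite{cdlr} obtained the expected bound for diagonal forms.
Colliot-Th\'el\`ene, Ojanguren, and Parimala~\cite{ctop} treated quadratic forms over
two-dimensional henselian domains with separably closed residue field, and
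Hu~\cite{hu-henselian} and Harbater, Hartmann, and Krashen~\cite{hhk} allowed other residue
fields. Hu~\cite{hu-laurent} obtained the expected bound for quadratic forms when $n=3$. For a
diagonal form, Weierstrass preparation makes the coefficients polynomial in one variable,
because units can be absorbed into $d$th powers. A general form has moduli, and this reduction
is not available.

\vspace{10pt}
Our aim is to prove theorems of Tsen--Lang type in every dimension and every degree. The main
one asks nothing about the shape of the form and holds in mixed characteristic too. In return,
it replaces the number of variables by the Birch rank~\cite{birch}. For a form $f$ over a field,
this is the codimension in affine space of the common zeros of the partial derivatives of $f$.
For a form over a local ring $R$, let $B(f)$ be the least Birch rank of $f$ over the residue
fields of the \emph{non-maximal} primes of $R$. No condition is imposed at the closed point,
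where $f$ may vanish to any order.

\begin{theorem}\label{thm:intro}
Let $R$ be a complete regular local ring of dimension $n\geq 1$ with algebraically closed
residue field, and let $f$ be a form of degree $d\geq 2$ over $R$. If
\[
B(f)\geq (2n+1)\,n!\,(d-1)^n+n,
\]
then $f$ has a non-trivial zero over $R$.
\end{theorem}

There are anisotropic forms with $B(f)\geq d^n-n+1$ (Example~\ref{ex:sharp}), so the bound is
sharp up to a factor depending only on $n$. For $n\geq 3$, we know of no earlier criterion of
this kind that is polynomial in $d$. The theorem has the following consequences and extensions.
\begin{enumerate}
\item Suppose that $d$ is a unit in $R$ and that any $n$ of $a_1,\ldots,a_N$ form a system of
parameters. Then $\sum a_iv_i^d$ is isotropic once $N\geq(2n+1)\,n!\,(d-1)^n+2n-1$.
\item A form as in the theorem represents every element of some power of $\m$.
\item The theorem holds for convergent power series.
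\item With other constants, it holds for systems of forms and over complete Cohen--Macaulay
local domains.
\end{enumerate}

The proof replaces division by an extremal argument. Among all zeros of $f$ modulo $\m^M$, we
take one whose Jacobian ideal has the least multiplicity, and we bound that multiplicity
independently of $M$. Newton's method then gives an exact zero. Counting the dimensions of
spaces of truncated solutions goes back to Lang, and controlling these spaces through the
singular locus is familiar from the work of Birch~\cite{birch} and
Musta\c{t}\u{a}~\cite{mustata}. The new difficulty when $n\geq 2$ is that the Jacobian ideal
moves in continuous families. We use Rees's theorem to hold its integral closure fixed, at a
cost linear in its colength.

Our second result gives the exact bound of Question~\ref{q:lang} for almost all forms.

\begin{theorem}\label{thm:introgeneric}
Let $k$ be algebraically closed of characteristic zero, and let $N>d^n$. For every $j$, the
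reductions modulo $\m^j$ of the anisotropic forms of degree $d$ in $N$ variables over
$k[[x_1,\ldots,x_n]]$ lie in a Zariski closed subset of codimension at least $j$. The isotropic
forms contain a subset that is open and dense in the $\m$-adic topology.
\end{theorem}

These results fall short of a full answer to Question~\ref{q:lang}. They leave open the forms
that have small Birch rank at some non-closed point and also lie in the exceptional set of
Theorem~\ref{thm:introgeneric}.

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:approx} bounds from above the
codimension of a certain space of jets in the singular locus, and Section~\ref{sec:singular}
bounds it from below. The two bounds are compared in Section~\ref{sec:main}, which contains
the main theorem and its consequences. Section~\ref{sec:generic} proves
Theorem~\ref{thm:introgeneric} and is independent of the preceding sections.

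\section{Jets and multiplicities}\label{sec:prelim}

Until Section~\ref{sec:generic}, unless stated otherwise, $(R,\m)$ is a complete
Cohen--Macaulay local domain of dimension $n\geq 1$, with algebraically closed residue field
$k$ and fraction field $K$. Length is denoted by $\ell$.

We view an $R$-module $M$ of finite length as an affine space over $k$ of dimension $\ell(M)$.
In equal characteristic this only requires a choice of coefficient field. In mixed
characteristic we use Greenberg's construction~\cite{greenberg-schemata} in its perfect form.
The module $M$ is a direct sum of modules of truncated Witt vectors, so the functor
$S\mapsto M\otimes_{W(k)}W(S)$ on perfect $k$-algebras is represented by the perfection of an
affine space of dimension $\ell(M)$. Perfection changes neither $k$-points nor the Zariski
topology, so the usual dimension theory applies.

In both cases submodules are closed, and maps given by polynomials over $R$ are morphisms.
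The affine line acts on $M$ through the lifts $[\lambda]\in R$ of the elements $\lambda\in k$,
taken in the coefficient field or as Teichm\"uller representatives. We will repeatedly use the
inequality
\begin{equation}\label{eq:fiber}
\dim_xX\leq\dim Y+\dim_x\varphi^{-1}(\varphi(x))
\end{equation}
for a morphism $\varphi:X\rightarrow Y$ and a point $x\in X(k)$.

For an $\m$-primary ideal $I$, write $e(I)$ for its Hilbert--Samuel multiplicity and
$\overline{I}$ for its integral closure. Set $e(R)=0$ for the unit ideal, and let $\mu=e(\m)$.
Thus $\mu=1$ when $R$ is regular. A reduction of $I$ is an ideal contained in $I$ with the same
integral closure. We need the following classical facts about $\m$-primary ideals $I$ and $I'$,
all of which can be found in~\cite{huneke-swanson}.
\begin{enumerate}
\item[(M1)] An element $a$ lies in $\overline{I}$ if and only if $\nu(a)\geq\nu(I)$ for every
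valuation $\nu$ of $K$ that is non-negative on $R$.
\item[(M2)] (Northcott--Rees.) The ideal $I$ has a reduction generated by $n$ elements. Elements
of $I$ generate a reduction if and only if their classes in $I/\m I$ have no common zero on
$\Proj\bigoplus_i I^i/\m I^i$. In particular, this is an open condition on $(I/\m I)^n$.
\item[(M3)] (Rees.) If $I\subseteq I'$, then $e(I)\geq e(I')$, with equality if and only if
$I'\subseteq\overline{I}$.
\item[(M4)] One has $\ell(R/I)\leq e(I)$, with equality if $I$ is generated by $n$ elements.
\item[(M5)] (Lech.) One has $e(I)\leq n!\,\mu\,\ell(R/I)$.
\item[(M6)] (Teissier, Rees--Sharp.) One has $e(II')^{1/n}\leq e(I)^{1/n}+e(I')^{1/n}$.
\end{enumerate}

Fix polynomials $f=(f_1,\ldots,f_r)$ over $R$ in $N\geq r$ variables. Let $g=(g_1,\ldots,g_t)$
be the list of $r\times r$ minors of the Jacobian matrix $Df$. For $v\in R^N$, let $J(v)$ be the
ideal generated by the $g_j(v)$. By Cramer's rule,
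\begin{equation}\label{eq:cramer}
J(v)R^r\subseteq Df(v)(R^N).
\end{equation}
The next lemma is a standard form of Newton's method; compare~\cite{tougeron}.

\begin{lemma}\label{lem:newton}
Suppose that $\m^b\subseteq J(v)$ and $f(v)\in\m^MR^r$, where $M>2b$. Then there is $v'\in R^N$
with $f(v')=0$ and $\m^b\subseteq J(v')$.
\end{lemma}

\begin{proof}
By~\eqref{eq:cramer}, there is $w\in\m^{M-b}R^N$ with $Df(v)w=-f(v)$. Then $f(v+w)$ lies in
$\m^{2(M-b)}R^r\subseteq\m^{M+1}R^r$. Since $w\equiv 0\bmod\m^{b+1}$, we have
$\m^b\subseteq J(v+w)+\m^{b+1}$, and so $\m^b\subseteq J(v+w)$ by Nakayama's lemma. Iterating
gives a sequence converging to a zero $v'\equiv v\bmod\m^{b+1}$, and the same use of Nakayama's
lemma shows that $\m^b\subseteq J(v')$.
\end{proof}

\begin{definition}
For an $\m$-primary ideal $\fj$, let
\[
C(\fj)=\{v\in(R/\fj)^N:g(v)=0\},\qquad s(\fj)=N\ell(R/\fj)-\dim C(\fj).
\]
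Thus $s(\fj)$ is the codimension of the space of $\fj$-jets that lie in the singular locus of
the map $f$.
\end{definition}

\section{Approximate zeros of least multiplicity}\label{sec:approx}

In this section the $f_i$ need not be homogeneous. Fix an $\m$-primary ideal $\q$. Call
$v\in R^N$ a zero modulo $\q$ if $f(v)\in\q R^r$, and put $I(v)=J(v)+\q$. Set
\[
\kappa=n+r(n+1),\qquad\beta=rn(n+1)/2.
\]
The point of the following estimate is that $\q$ does not appear in it.

\begin{proposition}\label{prop:upper}
Let $v^0$ be a zero modulo $\q$ for which $e(I(v^0))$ is as small as possible. Suppose that
$I(v^0)\neq R$, and let $\fj=\overline{I(v^0)}$. Then
\[
s(\fj)\leq\kappa\,e(\fj)+\beta.
\]
\end{proposition}

We first count the zeros modulo $\q$ that are close to a given one.

\begin{lemma}\label{lem:fiber}
Let $v$ be a zero modulo $\q$, and put $I=I(v)$ and $\fb=\m I$. The closed set
\[
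F=\{w\in(\fb/\m\q)^N:f(v+w)\in\q R^r\}
\]
has dimension at most $N\ell(\fb/\m\q)-r\ell(R/\q)+r\ell(R/\m I^2)$.
\end{lemma}

\begin{proof}
Write $D=Df(v)$. For $i\geq 0$, put $P_i=\m^i\fb R^N$ and $Q_i=D(P_i)+\q R^r$.
By~\eqref{eq:cramer}, $\m^i\fb IR^r\subseteq Q_i$. Since $\m^i\fb^2=\m^{i+1}\fb I$, Taylor
expansion gives
\begin{equation}\label{eq:taylor}
f(v+w+w')-f(v+w)-Dw'\in\m^i\fb^2R^r\subseteq Q_{i+1}
\end{equation}
for all $w\in P_0$ and $w'\in P_i$.

Let $F_i$ be the closed set of $w\in(\fb/\m\q)^N$ with $f(v+w)\in Q_i$. Taking $i=0$ and $w=0$
in~\eqref{eq:taylor} shows that $F_0=(\fb/\m\q)^N$. For large $i$ we have $Q_i=\q R^r$ and
$F_i=F$. Consider the morphism
\[
\varphi_i:F_i\rightarrow Q_i/Q_{i+1},\qquad w\mapsto f(v+w).
\]
By~\eqref{eq:taylor}, $F_i$ is stable under translation by $w'\in P_i$, and
$\varphi_i(w+w')=\varphi_i(w)+Dw'$. The map $D:P_i\rightarrow Q_i/Q_{i+1}$ is onto. Hence
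$\varphi_i$ is onto, and its fibers are translates of $F_{i+1}$. It follows that
$\dim F_i=\dim F_{i+1}+\ell(Q_i/Q_{i+1})$. Summing over $i$,
\[
\dim F=N\ell(\fb/\m\q)-r\ell(R/\q)+\ell(R^r/Q_0).
\]
Finally, $Q_0$ contains $\fb IR^r=\m I^2R^r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Write $I=I(v^0)$ and $e=e(I)=e(\fj)$. By (M2), $I$ has a reduction $\fg$ with $n$ generators.
We can write these generators as $\gamma_1(v^0),\ldots,\gamma_n(v^0)$, where
\[
\gamma_i(v)=\sum_j a_{ij}g_j(v)+q_i
\]
for some fixed $a_{ij}\in R$ and $q_i\in\q$. Note that $\gamma_i(v)\in I(v)$ for every $v$.

Let $V=(R/\m\q)^N$, and let $W\subseteq V$ be the closed set defined by
\[
f(v)\in\q R^r,\qquad\gamma_1(v),\ldots,\gamma_n(v)\in\fj.
\]
It contains the class of $v^0$, and it is a fiber of a morphism
$V\rightarrow(R/\q)^r\times(R/\fj)^n$. By~\eqref{eq:fiber},
\begin{equation}\label{eq:lowerW}
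\dim_{v^0}W\geq\dim V-r\ell(R/\q)-n\ell(R/\fj).
\end{equation}
Since $\m\q\subseteq\m\fj$, the $\gamma_i$ define a morphism $W\rightarrow(\fj/\m\fj)^n$. By
(M2), the points at which they generate a reduction of $\fj$ form an open neighborhood $W^\circ$
of $v^0$ in $W$.

We claim that $J(v)\subseteq\fj$ for every $v\in R^N$ whose class lies in $W^\circ$. The ideal
$I(v)$ contains the reduction $(\gamma_1(v),\ldots,\gamma_n(v))$ of $\fj$, which has
multiplicity $e$. So $e(I(v))\leq e$. But $v$ is a zero modulo $\q$, and therefore
$e(I(v))=e$ by the choice of $v^0$. In particular $I(v)\neq R$, and (M3) gives
$I(v)\subseteq\fj$. This proves the claim.

Now put $\fb=\m I$, and project $W^\circ$ to $(R/\fb)^N$. By the claim, the image lies in the
inverse image of $C(\fj)$, which has dimension $N\ell(R/\fb)-s(\fj)$. The fiber through $v^0$
lies in $v^0+F$, where $F$ is the set of Lemma~\ref{lem:fiber} for $v^0$.
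Thus~\eqref{eq:fiber} gives
\[
\dim_{v^0}W\leq\dim V-s(\fj)-r\ell(R/\q)+r\ell(R/\m I^2).
\]
When we compare this with~\eqref{eq:lowerW}, the terms involving $\q$ cancel, leaving
\[
s(\fj)\leq n\ell(R/\fj)+r\ell(R/\m I^2).
\]
By (M4), $\ell(R/\fj)\leq\ell(R/\fg)=e$. The $R/\fg$-module $\fg/\fg^2$ has $n$ generators, and
$\fg^2$ has $n(n+1)/2$ generators. Hence
\[
\ell(R/\m I^2)\leq\ell(R/\m\fg^2)\leq(n+1)e+n(n+1)/2,
\]
and the proposition follows.
\end{proof}

\section{Jets in the singular locus}\label{sec:singular}

From now on $f_i$ is a form of degree $d_i\geq 1$. The minors $g_j$ are then forms of degree
\[
\delta=\sum_{i=1}^r(d_i-1),
\]
and we assume that $\delta\geq 1$.

\begin{definition}
The Birch rank of $f$ at a prime $\p$ of $R$ is the codimension of the locus $g=0$ in affine
$N$-space over the residue field of $\p$. Let $B(f)$ be its minimum over all $\p\neq\m$.
\end{definition}

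\begin{proposition}\label{prop:lower}
Suppose that $h=B(f)-n+1$ is positive. There is an integer $c\geq 1$ such that every integrally
closed $\m$-primary ideal $\fj$ satisfies
\[
e(\fj)^{1/n}\leq c\mu^{1/n}+\delta\left(\frac{n!\,\mu\,s(\fj)}{h}\right)^{1/n}.
\]
\end{proposition}

The proof restricts $g$ to a linear space that meets the singular locus only over the closed
point.

\begin{lemma}\label{lem:linear}
There are a direct summand $L\cong R^h$ of $R^N$ and an integer $c\geq 1$ with the following
property. If $y=(y_1,\ldots,y_h)\in L$ and $\nu$ is a valuation of $K$ that is non-negative on
$R$, then
\[
\min_j\nu(g_j(y))\leq c\,\nu(\m)+\delta\min_i\nu(y_i).
\]
\end{lemma}

\begin{proof}
Let $U=\Spec R\smallsetminus\{\m\}$, and let $\Sigma\subseteq\PP^{N-1}_U$ be defined by $g=0$.
The scheme $U$ has dimension $n-1$, and the fibers of $\Sigma\rightarrow U$ have dimension at
most $N-1-B(f)$. So $\dim\Sigma\leq N-h-1$.

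For $\lambda\in k$, consider the hyperplane
$v_1+[\lambda]v_2+\cdots+[\lambda]^{N-1}v_N=0$. It defines a direct summand of $R^N$. The
differences of distinct lifts $[\lambda]$ are units, so any point of $\PP^{N-1}_R$ lies on at
most $N-1$ of these hyperplanes. As $k$ is infinite, one of them contains no irreducible
component of $\Sigma$, and intersecting with it lowers the dimension of $\Sigma$ if $\Sigma$ is
not empty. Repeat this inside the hyperplane. After $N-h$ steps we reach a summand $L$ of rank
$h$ whose projectivization misses $\Sigma$.

The zero scheme of $g|_L$ in $\PP^{h-1}_R$ therefore lies set-theoretically over $\m$. So there
is $c\geq 1$ such that, on each chart $y_i\neq 0$, the ideal generated by the functions
$g_j(y)/y_i^\delta$ contains $\m^c$. Given $\nu$ and $y\neq 0$, choose $i$ with $\nu(y_i)$
minimal. Then $y/y_i$ is a point of the $i$th chart with values in the valuation ring of $\nu$,
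and evaluating there gives the inequality. The case $y=0$ is trivial.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Take $L$ and $c$ from the lemma. Let $\fa$ be the set of $a\in R$ such that
\[
c\,\nu(\m)+\delta\,\nu(a)\geq\nu(\fj)
\]
for all valuations $\nu$ of $K$ that are non-negative on $R$. This is an ideal containing $\fj$,
and $\m^c\fa^\delta\subseteq\fj$ by (M1). The lemma shows that
\[
C(\fj)\cap(L/\fj L)\subseteq\fa L/\fj L.
\]

Since the $g_j$ are homogeneous, $C(\fj)$ is stable under the scaling action of the affine
line. So is each of its irreducible components, and hence each of them contains the origin.
Apply~\eqref{eq:fiber} at the origin to the projection from $C(\fj)$ to the quotient of
$(R/\fj)^N$ by $L/\fj L$. This gives
\[
\dim C(\fj)\leq(N-h)\ell(R/\fj)+h\,\ell(\fa/\fj),
\]
that is, $s(\fj)\geq h\,\ell(R/\fa)$. On the other hand, (M3), (M6), and (M5) give
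\[
e(\fj)^{1/n}\leq e(\m^c\fa^\delta)^{1/n}\leq c\mu^{1/n}+\delta\,e(\fa)^{1/n}
\leq c\mu^{1/n}+\delta\big(n!\,\mu\,\ell(R/\fa)\big)^{1/n}.
\]
These inequalities also hold when $\fa=R$. Combining the two estimates completes the proof.
\end{proof}

\section{The Tsen--Lang theorem}\label{sec:main}

We can now prove our main result. Theorem~\ref{thm:intro} is the case $r=\mu=1$.

\begin{theorem}\label{thm:main}
Let $R$ be a complete Cohen--Macaulay local domain of dimension $n\geq 1$ and multiplicity
$\mu$, with algebraically closed residue field. Let $f=(f_1,\ldots,f_r)$ be forms over $R$ of
positive degrees $d_i$, with $\delta=\sum(d_i-1)\geq 1$. If
\[
B(f)\geq\big(n+r(n+1)\big)\,n!\,\mu\,\delta^n+n,
\]
then there is $v\in R^N$ such that $f(v)=0$ and $J(v)$ contains a power of $\m$. In particular,
$v\neq 0$.
\end{theorem}

\begin{proof}
With $h=B(f)-n+1$, the hypothesis says that $\kappa\,n!\,\mu\,\delta^n<h$. Let $c$ be as in
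Proposition~\ref{prop:lower}, and consider the inequality
\begin{equation}\label{eq:bounded}
e^{1/n}\leq c\mu^{1/n}+\delta\left(\frac{n!\,\mu\,(\kappa e+\beta)}{h}\right)^{1/n}.
\end{equation}
As $e$ tends to infinity, the ratio of the right side to the left tends to
$(\kappa\,n!\,\mu\,\delta^n/h)^{1/n}<1$. So there is an integer $b\geq 1$ such
that~\eqref{eq:bounded} implies $e\leq b$.

Take $\q=\m^{2b+1}$. Zeros modulo $\q$ exist, since the origin is one. Choose one, $v^0$, for
which $e=e(I(v^0))$ is minimal. If $I(v^0)=R$, then $e=0$. Otherwise,
Propositions~\ref{prop:upper} and~\ref{prop:lower}, applied to $\fj=\overline{I(v^0)}$, show
that $e$ satisfies~\eqref{eq:bounded}. In either case $\ell(R/I(v^0))\leq e\leq b$, and so
\[
\m^b\subseteq I(v^0)=J(v^0)+\m^{2b+1}.
\]
By Nakayama's lemma, $\m^b\subseteq J(v^0)$. Lemma~\ref{lem:newton} now gives a zero $v$ with
$\m^b\subseteq J(v)$. It is not the origin, because $J(0)=0$.
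\end{proof}

\begin{corollary}
Under the hypotheses of the theorem, the image of $f:R^N\rightarrow R^r$ contains $\m^MR^r$ for
some $M$.
\end{corollary}

\begin{proof}
Take $v$ and $b$ as in the proof. For $a\in\m^{2b+1}R^r$, apply Lemma~\ref{lem:newton} to the
polynomials $f-a$ at $v$.
\end{proof}

\begin{corollary}
Theorem~\ref{thm:intro} holds for every excellent henselian regular local ring of dimension
$n\geq 1$ with algebraically closed residue field. In particular, it holds for the ring
$\CC\{x_1,\ldots,x_n\}$ of convergent power series.
\end{corollary}

\begin{proof}
A non-maximal prime of the completion lies over a non-maximal prime of the ring, so $B(f)$ does
not drop on completion. We get a non-trivial zero over the completion. By the approximation
theorem of Artin~\cite{artin} and Popescu~\cite{popescu}, a solution of polynomial equations
over the completion of an excellent henselian local ring is a limit of solutions over the ring
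itself. A close enough one is non-trivial.
\end{proof}

\begin{corollary}\label{cor:diagonal}
Let $R$ be as in Theorem~\ref{thm:intro}, and let $d\geq 2$ be a unit in $R$. Suppose that every
non-maximal prime contains at most $u$ of the elements $a_1,\ldots,a_N$. If
\[
N\geq(2n+1)\,n!\,(d-1)^n+n+u,
\]
then $\sum a_iv_i^d$ is isotropic.
\end{corollary}

\begin{proof}
The Birch rank at $\p$ is the number of $a_i$ not in $\p$, so $B(f)\geq N-u$.
\end{proof}

The next example shows that the exponent $n$ cannot be lowered.

\begin{example}\label{ex:sharp}
Let $R=k[[x_1,\ldots,x_n]]$, and let $d\geq 2$ be invertible in $k$. For
$\alpha\in\{0,\ldots,d-1\}^n$, put
\[
a_\alpha=x^\alpha+\sum_{i=1}^n\lambda_{\alpha i}x_i^{2nd},\qquad\lambda_{\alpha i}\in k,
\]
and let $f=\sum_\alpha a_\alpha v_\alpha^d$. Let $\nu$ be the monomial valuation with weights
$\omega_i\in[1,2)$ that are linearly independent over $\QQ$. Then
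$\nu(a_\alpha)=\sum\alpha_i\omega_i$, and these values are distinct modulo $d$ times the value
group. So the non-zero terms of $f(v)$ have distinct values, and $f$ is anisotropic.

Choose the vectors $\lambda_\alpha\in k^n$ one at a time, so that $a_\alpha$ avoids every
non-maximal prime that is minimal over an ideal generated by some of the earlier coefficients.
This is possible because there are finitely many such primes, and each omits some $x_i$ and so
excludes at most a proper affine subspace of $k^n$. A non-maximal prime containing $n$ of the
$a_\alpha$ would then have height at least $n$, which is impossible. Hence $B(f)\geq d^n-n+1$.
\end{example}

\section{Generic forms}\label{sec:generic}

In this section $k$ is a $C_i$ field of characteristic zero, and $R=k[[x]]$ with
$x=(x_1,\ldots,x_n)$. We use the theorem of Lang and Nagata~\cite{lang,nagata}: over $k$, any
$r$ forms of degree $d$ in more than $rd^i$ variables have a common non-trivial zero.

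It costs nothing to work in an arbitrary polynomial family, whose members may all be singular.
Let $\Phi(x,c;v)$ be a form of degree $d$ in $v=(v_1,\ldots,v_N)$, with coefficients in
$k[x,c_1,\ldots,c_m]$. Call $c\in R^m$ isotropic if the form $\Phi(x,c(x);v)$ is isotropic over
the fraction field $K$ of $R$. Let $P_j=(R/\m^j)^m$, viewed as the affine space of $m$-tuples of
polynomials of degree less than $j$. Let $H_j$ be the space of $m$-tuples of forms of degree
$j$, so that $P_{j+1}=P_j\times H_j$.

\begin{theorem}\label{thm:generic}
Suppose that $N>d^{n+i}$. For every $j\geq 0$ and every integral closed subvariety
$T\subseteq P_j$, there is a dense open subset $U\subseteq T\times H_j$ such that every
$c\in R^m$ whose reduction modulo $\m^{j+1}$ lies in $U(k)$ is isotropic.
\end{theorem}

The proof runs Tsen's argument with parameters and then substitutes power series for the
parameters. Substitutions of this kind are familiar from P{\l}oski's form of Artin
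approximation~\cite{ploski}.

\begin{proof}
Let $z=(z_1,\ldots,z_n)$ be new variables. There is an integer $D$ such that the coefficients
of $\Phi(z,p(z)+\sigma(z);v)$ have degree at most $D$ in $z$, for all $(p,\sigma)\in T\times H_j$.
Since $N>d^{n+i}$, we can choose $a$ so large that
\[
N\binom{a+n}{n}>d^i\binom{da+D+n}{n}.
\]
Let $A$ be the affine space of $N$-tuples of polynomials in $z$ of degree at most $a$. Let
$Y\subseteq T\times H_j\times(A\smallsetminus\{0\})$ be the scheme of triples $(p,\sigma,u)$ such
that
\begin{equation}\label{eq:identity}
\Phi\big(z,p(z)+\sigma(z);u(z)\big)=0
\end{equation}
identically in $z$. By the theorem of Lang and Nagata, $Y(k)\rightarrow(T\times H_j)(k)$ is
onto. Partition $Y$ into finitely many smooth locally closed subvarieties. By generic
smoothness, there is a dense open subset $U\subseteq T\times H_j$ over which each of them is
smooth.

Suppose that $c$ reduces to $(p,\sigma_0)\in U(k)$. Write
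\[
c=p(x)+\sum_{|\alpha|=j}\sigma_\alpha x^\alpha,\qquad\sigma_\alpha\in R^m.
\]
Then $\sigma(z)=\sum\sigma_\alpha z^\alpha$ is an $R$-point of $H_j$ that reduces to $\sigma_0$,
so $(p,\sigma)$ is an $R$-point of $U$. Choose a $k$-point of $Y$ over $(p,\sigma_0)$. It lies in
a piece that is smooth over $U$, so Hensel's lemma lifts it to an $R$-point $(p,\sigma,u)$ of
$Y$. Thus $u\in R[z]^N$ is non-zero, and~\eqref{eq:identity} holds in $R[z]$.

We would like to set $z=x$, but $u(x)$ might vanish. Since $k$ is infinite, there is
$\xi\in k^n$ such that $u(x+\tau\xi)\in R[\tau]^N$ is non-zero. Write it as $\tau^l\tilde u(\tau)$
with $\tilde u(0)\neq 0$. Substitute $z=x+\tau\xi$ in~\eqref{eq:identity}, divide by $\tau^{dl}$,
and set $\tau=0$. The result is $\Phi(x,c(x);\tilde u(0))=0$.
\end{proof}

Theorem~\ref{thm:introgeneric} is the case of the next corollary in which $i=0$ and $\Phi$ is
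the universal form, whose coefficients are $c_1,\ldots,c_m$.

\begin{corollary}
Suppose that $N>d^{n+i}$. Let $E_j\subseteq P_j$ be the Zariski closure of the reductions of
those $c\in R^m$ that are not isotropic. Then $\codim E_j\geq j$. Moreover, the isotropic
elements contain an $\m$-adically open and dense subset of $R^m$.
\end{corollary}

\begin{proof}
Apply the theorem to each irreducible component $T$ of $E_j$, obtaining open sets $U_T$. Then
$E_{j+1}$ lies in the union of the closed sets $(T\times H_j)\smallsetminus U_T$. So the
codimension grows by at least one at each step. For the second statement, take $T$ to be a
$k$-point $p$ of $P_j$. The set $U(k)$ is not empty, and so the coset $p+\m^jR^m$ contains a
coset of $\m^{j+1}R^m$ consisting of isotropic elements.
\end{proof}

Genericity is needed in only one degree, as the last corollary makes explicit.

\begin{corollary}
Let $f$ be a form of degree $d$ in more than $d^n$ variables over $\CC[[x_1,\ldots,x_n]]$.
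Suppose that for some $j$ the Taylor coefficients of degree $j$ of the coefficients of $f$ are
algebraically independent over the field $k_0$ generated by those of lower degree. Then $f$ is
isotropic.
\end{corollary}

\begin{proof}
Let $\Phi$ be the universal form, and let $T$ be the reduction of $f$ modulo $\m^j$, which is a
$k_0$-point of $P_j$. The scheme $Y$ in the proof of Theorem~\ref{thm:generic} is defined over
$k_0$, so its partition and the set $U$ can be chosen over $k_0$. A point of $H_j$ whose
coordinates are algebraically independent over $k_0$ lies in every such $U$.
\end{proof}

The most visible restriction in Theorem~\ref{thm:intro} is that the rank must be large at
every non-closed point.

\begin{question}
Does Theorem~\ref{thm:intro} hold, perhaps with a larger constant, if the Birch rank is bounded
below only at the generic point of $\Spec R$?
\end{question}

A positive answer would reach arbitrary forms. Indeed, let $f$ be any form in $N$ variables over
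$\CC[[x_1,\ldots,x_{n-1}]]$, and let $f_0$ be the Fermat form of the same degree. Then $f+x_nf_0$
has Birch rank $N$ at the generic point, and a zero of it that is not divisible by $x_n$ reduces
to a non-trivial zero of $f$.

\end{document}
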